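\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{conj}[defn]{Conjecture}
\newtheorem*{rem}{Remark}
\newtheorem*{nota}{Notation}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\def\m{\mathfrak m}
\def\n{\mathfrak n}

\begin{document}

\title{Complete intersection operators need not commute on high syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Free resolutions over a complete intersection carry operators of degree $-2$ which commute up to homotopy. We disprove Eisenbud's conjecture that they can be chosen to commute on the minimal resolution of a high syzygy. It fails over every complete intersection of codimension at least three, and in every positive complexity. More strongly, each such ring has an explicit module whose cohomology is not finitely generated over any commuting family of chain endomorphisms of a tail of its minimal resolution. This stronger failure occurs in every complexity from three to the codimension, and in no smaller complexity. The obstruction can be described using the mixed generator in the Koszul dual of a distributive law, which has an analogue in the operadic treatment of derived $A_\infty$-algebras.
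\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Minimal free resolutions over a complete intersection are usually infinite, and much of what is known about them comes from a family of operators. Let $R=Q/(f_1,\dots,f_c)$, where $(Q,\n,k)$ is a regular local ring and $f_1,\dots,f_c\in\n^2$ is a regular sequence. Eisenbud~\cite{Eis80} constructed chain endomorphisms $t_1,\dots,t_c$ of degree $-2$ on any complex of free $R$-modules. They commute up to homotopy, and they make $\Ext_R(M,k)$ a finitely generated module over a polynomial ring, as in Gulliksen's theorem~\cite{Gul74}. On the standard resolutions of Tate~\cite{Tat57} and Shamash~\cite{Sha69} they commute exactly. Eisenbud conjectured that this can also be arranged on minimal resolutions.

Avramov, Gasharov and Peeva~\cite[Section 9]{AGP97} showed that the conjecture cannot be expected to hold from the start of a resolution. What remained was the asymptotic form, in which the module may be replaced by a high syzygy. This holds in codimension two; see Avramov and Buchweitz~\cite{AB00} and Eisenbud and Peeva~\cite{EP16}. In arbitrary codimension, Eisenbud and Peeva proved that for general generators one of the operators can be made to commute with all the others, and they recorded the full statement as open. To our knowledge it has remained so.

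In this paper we show that the asymptotic conjecture is false over every complete intersection of codimension $c\geq3$. One counterexample is the module
\begin{equation}\label{eq:M}
M=\n\big/\big(\n f_1+\n f_2+(f_3,\dots,f_c)\big).
\end{equation}
There are others of each complexity from $1$ to $c$ (Theorem~\ref{thm:main}). For the module~(\ref{eq:M}) it does not help to use different operators, such as powers of the $t_i$ or another system of parameters. No commuting family of chain endomorphisms of a tail of its minimal resolution makes the cohomology finitely generated (Theorem~\ref{thm:finite}). The table shows what can be achieved on a tail of a minimal resolution.

\smallskip
\begin{center}
\begin{tabular}{cccc}
codimension & complexity & commuting $t_1,\dots,t_c$ & commuting family with $\Ext$ finite\\
\hline
$c\leq2$ & any & always & always\\
$c\geq3$ & $1$ or $2$ & can fail & always\\
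$c\geq3$ & $3,\dots,c$ & can fail & can fail\\
\hline
\end{tabular}
\end{center}
\medskip

The method has a parallel in the work of Livernet, Roitzheim and Whitehouse~\cite{LRW13} on derived $A_\infty$-algebras. They join two structures by a distributive law and resolve the pair as a single Koszul object. The homotopy for the distributive law then becomes part of the structure. We use a homotopy for the law $t_1t_2=t_2t_1$ to obtain a secondary operation on $\Ext_R(M,k)$. The homotopy in question is one of the higher CI operators of Eisenbud, Peeva and Schreyer~\cite{EPS19}, and the operation is a form of matric Massey product~\cite{May69}. Related Massey products occur in the Tate cohomology of the Klein four-group~\cite{BKS04}. Our modules are cones on cohomology operators, a familiar device in the theory of support varieties~\cite{AI07}. The new points are the constraints that strict commutativity places on this operation, and the modules that violate them in arbitrarily high degree.

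\bigskip
Section~\ref{sec:review} recalls the operators, the conjecture and Tate's resolution. In Section~\ref{sec:mixed} we construct the secondary operation and prove that it is natural. Section~\ref{sec:main} contains the counterexamples. In Section~\ref{sec:finite} we rule out arbitrary commuting families, using local cohomology. Section~\ref{sec:two} proves the positive entries of the table. A few remaining questions are collected at the end.

\section{A review of known results}\label{sec:review}

We keep the notation $Q,\n,k,f_i,R$ of the introduction, and write $\m$ for the maximal ideal of $R$. All $R$-modules to be resolved are finitely generated. Let
\[
S=k[\chi_1,\dots,\chi_c],\qquad |\chi_i|=2.
\]

A \emph{free complex} is a bounded below chain complex $(C,\partial)$ of finitely generated free $R$-modules. It is \emph{minimal} if $\partial C\subset\m C$. Its \emph{tails} are the quotient complexes $C_{\geq n}=C/C_{<n}$. We put
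\[
H(C)=H^*(\Hom_R(C,k)),
\]
where the coboundary of a cochain $z$ is the composite $z\partial$. If $F$ is the minimal resolution of $M$, then $H(F_{\geq n})=\Ext_R^{\geq n}(M,k)$. Commutators are graded.

\subsection{Complete intersection operators}

\begin{defn}\cite{Eis80}
A \emph{lifting} of a free complex $C$ consists of a graded free $Q$-module $\widetilde C$ with $\widetilde C\otimes_QR=C$, an endomorphism $D$ of degree $-1$ reducing to $\partial$, and endomorphisms $t_1,\dots,t_c$ of degree $-2$ such that
\[
D^2=\sum_if_it_i.
\]
The induced endomorphisms of $C$, also written $t_i$, are called \emph{CI operators}.
\end{defn}

Liftings exist because $\partial^2=0$. The CI operators are chain maps which commute up to homotopy, and $\chi_i[z]=[zt_i]$ makes $H(C)$ an $S$-module which is independent of the lifting. These facts will be recovered in Section~\ref{sec:mixed}.

\begin{thm}\cite{Gul74,AS98}\label{thm:gulliksen}
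For every $R$-module $M$, the $S$-module $\Ext_R(M,k)$ is finitely generated.
\end{thm}

The Krull dimension of this module is the \emph{complexity} of $M$.

\begin{defn}
Let $F$ be the minimal resolution of $M$.
\begin{itemize}
\item We say that $M$ \emph{has commuting operators} if some tail of $F$ has a lifting whose CI operators commute as endomorphisms of that tail.
\item We say that $M$ is \emph{strictly finite} if some tail $F_{\geq n}$ has commuting chain endomorphisms $\eta_1,\dots,\eta_r$, of negative even degrees, such that $H(F_{\geq n})$ is finitely generated over $k[\eta_1,\dots,\eta_r]$.
\end{itemize}
\end{defn}

Both properties pass from a tail to all later tails, so neither changes when $M$ is replaced by a syzygy. The first does not depend on the generators $f_i$, since a change of generators transforms the $t_i$ by an invertible matrix. It implies the second by Theorem~\ref{thm:gulliksen}. Here is the asymptotic form of Eisenbud's conjecture.

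\begin{conj}\cite{Eis80,AGP97,EP16}\label{conj}
Every $R$-module has commuting operators.
\end{conj}

\subsection{The Tate resolution}

Call a lifting \emph{strict} if the $t_i$ commute with $D$ and with each other, already over $Q$.

Let $x_1,\dots,x_e$ be a regular system of parameters of $Q$. Let $(\bigwedge Q^e,\kappa)$ be its Koszul complex, with $\kappa\varepsilon_s=x_s$. Choose $\theta_i\in\n Q^e$ with $\kappa\theta_i=f_i$. Let $\widetilde X$ be the free $\bigwedge Q^e$-module on symbols $w^{(\alpha)}$ of degree $2|\alpha|$, for $\alpha\in\mathbb N^c$. The operator $t_i$ lowers $\alpha_i$ by one, and gives zero if $\alpha_i=0$. Put
\[
D=\kappa+\sum_i(\theta_i\wedge-)\,t_i.
\]
Then $D^2=\sum f_it_i$, so this is a strict lifting of $X=\widetilde X\otimes_QR$.

\begin{thm}\cite{Tat57}
The complex $X$ is the minimal free resolution of $k$.
\end{thm}

In particular $H(X)=\Lambda\otimes_kS$, where $\Lambda$ is the graded dual of $\bigwedge k^e$.

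\section{The mixed operator}\label{sec:mixed}

From now on $c\geq2$. We single out the operators $t_1$ and $t_2$.

\subsection{A distributive law}

Regard $R[t_1]$ and $R[t_2]$ as operads concentrated in arity one. The rule $t_1t_2\mapsto t_2t_1$ is a distributive law, with composite $R[t_1,t_2]$. As for the operad of bidgas in~\cite[Section 2]{LRW13}, the Koszul dual of the composite is the composite of the Koszul duals. Besides the unit, it has one basis element for each operator and one mixed element. Its cobar construction is therefore the free algebra on $t_1,t_2,u$, with $du=t_1t_2-t_2t_1$. The generator $u$ corresponds to the operation $m_{12}$ of a derived $A_\infty$-algebra, which is the homotopy for the Leibniz rule.

Every free complex is a module over this cobar construction. The next lemma gives the action explicitly, and its formulas are all that the proofs will use; compare~\cite{EPS19}.

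\begin{lem}\label{lem:u}
For any lifting there are endomorphisms $u_{ij}$ of $\widetilde C$ of degree $-3$, with $u_{ii}=0$ and $u_{ij}=-u_{ji}$, such that
\begin{equation}\label{eq:uij}
[D,t_i]=\sum_jf_ju_{ij}.
\end{equation}
For any such choice, the reduction $u$ of $u_{21}$ satisfies
\begin{equation}\label{eq:u}
t_1t_2-t_2t_1=\partial u+u\partial\qquad\text{on }C.
\end{equation}
\end{lem}

\begin{proof}
Since $D$ commutes with $D^2$, we have $\sum_if_i[D,t_i]=0$. The relations on a regular sequence are generated by the Koszul relations. Applying this to the values on a basis of $\widetilde C$ gives the $u_{ij}$.

Now take the commutator of~(\ref{eq:uij}) with $D$. The left side becomes $[D^2,t_i]$, so
\[
\sum_jf_j\big([t_j,t_i]-[D,u_{ij}]\big)=0.
\]
The coefficients of a relation on $f_1,\dots,f_c$ vanish modulo $(f_1,\dots,f_c)$. The case $i=2$, $j=1$ is~(\ref{eq:u}).
\end{proof}

By~(\ref{eq:uij}) the $t_i$ are chain maps on $C$. We include a choice of the $u_{ij}$ in the data of a lifting. For a strict lifting we take $u_{ij}=0$.

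\subsection{A secondary operation}

\begin{nota}
For an $S$-module $H$, put
\[
A(H)=\{\xi\in H:\chi_1\xi=\chi_2\xi=0\},\qquad \overline H=H/(\chi_1,\chi_2)H.
\]
\end{nota}

\begin{defn}
Let $C$ be a free complex with a lifting, and let $\xi=[z]\in A(H(C))$. Choose cochains $y_1,y_2$ with $zt_i=y_i\partial$. We define
\[
\Phi(\xi)=[\,y_1t_2-y_2t_1-zu\,]\in\overline{H(C)}.
\]
\end{defn}

The cochain in brackets is a cocycle, because by~(\ref{eq:u}) its coboundary is
\[
z(t_1t_2-t_2t_1)-zu\partial=z\partial u=0.
\]
Adding cocycles to the $y_i$ changes its class by an element of $(\chi_1,\chi_2)H(C)$. If $z$ is replaced by $z+v\partial$, we may replace $y_i$ by $y_i+vt_i$, and the cocycle changes by $vu\partial$. Hence $\Phi$ is well defined. It raises degree by three.

\begin{prop}\label{prop:natural}
Let $\varphi\colon C\to C'$ be a map of free complexes, with arbitrary liftings. Then $\varphi^*\colon H(C')\to H(C)$ is $S$-linear and commutes with $\Phi$. In particular, $\Phi$ does not depend on the lifting.
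\end{prop}

\begin{proof}
We first show that a lifting of a degreewise split subcomplex $B\subset B'$ extends to $B'$. Write $\widetilde B'=\widetilde B\oplus P$ with $P$ free. On a basis of $P$, define $D$ by lifting $\partial$. Next define the $t_i$ on this basis by dividing $D^2$ by the $f_i$. Finally define the $u_{ij}$ on it as in Lemma~\ref{lem:u}. The inclusion then commutes exactly with the $t_i$ and with $u$. So the induced map on cohomology is $S$-linear and commutes with $\Phi$.

Now let $B'$ be the mapping cylinder of $\varphi$. It contains $B=C\oplus C'$ as a degreewise split subcomplex, and we extend the sum of the two given liftings. Let $\iota\colon C\to B'$ and $\iota'\colon C'\to B'$ be the inclusions. Then $\iota'$ is a homotopy equivalence and $\iota\simeq\iota'\varphi$. Thus $\varphi^*=\iota^*(\iota'^*)^{-1}$ has the required properties.
\end{proof}

Replacing $D$ by $-D$ does not affect the equation for the $t_i$. Consequently, a homogeneous endomorphism of $C$ of any degree which commutes or anticommutes with $\partial$ acts $S$-linearly on $H(C)$.

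\begin{defn}
A free complex $C$ is \emph{obstructed} if there are classes $\xi\in A(H(C))$ of arbitrarily high degree for which $\Phi(\xi)$ has no representative in $A(H(C))$.
\end{defn}

The projection $C\to C_{\geq n}$ induces an isomorphism on $H$ in degrees greater than $n$. By Proposition~\ref{prop:natural}, being obstructed is therefore unaffected by passing to a tail or to a homotopy equivalent complex.

\begin{cor}\label{cor:obstruction}
Let $C$ be a minimal free complex. It is not obstructed if either of the following holds.
\begin{enumerate}
\item For some lifting, $t_1t_2=t_2t_1$ on $C$.
\item There is a map $C\to C'$ of free complexes for which $H(C')\to H(C)$ is injective with image $A(H(C))$.
\end{enumerate}
\end{cor}

\begin{proof}
In the first case, $u$ anticommutes with $\partial$ by~(\ref{eq:u}). It therefore acts $S$-linearly on $H(C)$ and preserves $A(H(C))$. Since $C$ is minimal, we can take $y_1=y_2=0$. Then $\Phi([z])$ is represented by $-[zu]$, which lies in $A(H(C))$.

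In the second case, every $\xi\in A(H(C))$ is the image of some $\xi'\in H(C')$. By injectivity, $\xi'$ is killed by $\chi_1$ and $\chi_2$. The image of a representative of $\Phi(\xi')$ lies in $A(H(C))$ and represents $\Phi(\xi)$.
\end{proof}

\section{The counterexamples}\label{sec:main}

Assume that $c\geq3$ and fix $d$ with $1\leq d\leq c$. We are going to construct a module of complexity $d$ whose minimal resolution is obstructed.

\subsection{The modules $M_d$}

Define $(m_1,\dots,m_c)$ to be
\[
\begin{cases}
(2,2,\infty,1,\dots,1),&\text{if }d=1,\\
(2,\infty,\infty,1,\dots,1),&\text{if }d=2,\\
(\infty,\dots,\infty,1,\dots,1)\text{ with $d$ entries }\infty,&\text{if }d\geq3.
\end{cases}
\]
In each case exactly $d$ entries are infinite. Let $\widetilde Y\subset\widetilde X$ be spanned over $\bigwedge Q^e$ by the $w^{(\alpha)}$ with $\alpha_i<m_i$ for all $i$. It is stable under $D$ and the $t_i$, so it is a strict lifting of a minimal free complex $Y$. We have
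\[
V:=H(Y)=\Lambda\otimes_kS/(\chi_i^{m_i}:m_i<\infty).
\]
The complex $Y$ is obtained from $X$ by successively taking the kernels of the surjective chain maps $t_i^{m_i}$, for $m_i<\infty$. The long exact sequences show that its homology is bounded.

Now form the cone on the pair $(t_1,t_2)$. Explicitly, put
\[
\widetilde G_j=\widetilde Y_{j+1}\oplus\widetilde Y_j\oplus\widetilde Y_j,\qquad
D(p,q_1,q_2)=(-Dp,\ Dq_1+t_1p,\ Dq_2+t_2p),
\]
and let the $t_i$ act diagonally. This is a strict lifting of a free complex $G$, whose homology is again bounded. For large $n_0$, the tail $G_{\geq n_0}$ is thus a free resolution of a module, which we call $M_d$. Increasing $n_0$ only replaces $M_d$ by a syzygy, up to free summands, so we can take $M_d$ to be maximal Cohen--Macaulay.

Let $F$ be the minimal resolution of $M_d$, indexed so that it starts in degree $n_0$. It is homotopy equivalent to $G_{\geq n_0}$.

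\begin{lem}\label{lem:explicit}
For $d=c$, the tail $G_{\geq0}$ is a free resolution of the module~(\ref{eq:M}).
\end{lem}

\begin{proof}
Here $Y=X$. The complex $G_{\geq0}$ contains $X\oplus X$, and the quotient is $X_{\geq1}$ shifted down by one, which resolves $\m$. So $G_{\geq0}$ has homology only in degree zero.

We compute the cokernel of $G_1\to G_0=X_1\oplus R\oplus R$. Write $g_1,g_2$ for the generators of the last two summands. The Koszul relations turn $X_1$ into $\n/\n(f_1,\dots,f_c)$, and $\theta_i$ becomes $f_i$. The relations from the $w^{(\alpha)}$ with $|\alpha|=1$ are $g_1=f_1$, $g_2=f_2$ and $f_i=0$ for $i\geq3$. The remaining relations, $\m g_1=\m g_2=0$, follow from these. Eliminating $g_1$ and $g_2$ gives~(\ref{eq:M}).
\end{proof}

\subsection{Computing the operation}

\begin{prop}\label{prop:compute}
There is an isomorphism of $S$-modules $H(G)\cong\overline V\oplus Z$, where $\overline V$ is shifted down by one and
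\[
Z=\{(b_1,b_2)\in V\oplus V:\chi_1b_1+\chi_2b_2=0\}.
\]
For $a\in V$ with class $\bar a\in\overline V$, the element $\Phi(\bar a)$ is represented by $(\chi_2a,-\chi_1a)\in Z$. The complexes $G$ and $F$ are obstructed, and $M_d$ has complexity $d$.
\end{prop}

\begin{proof}
A cochain of degree $j$ on $G$ is a triple $(a,b_1,b_2)\in V^{j+1}\oplus V^j\oplus V^j$. As $Y$ is minimal,
\[
(a,b_1,b_2)\partial=(\chi_1b_1+\chi_2b_2,0,0).
\]
This gives the description of $H(G)$. For $z=(a,0,0)$ we can take $y_1=(0,a,0)$ and $y_2=(0,0,a)$. The lifting is strict, so $u=0$, and
\[
y_1t_2-y_2t_1=(0,\chi_2a,-\chi_1a).
\]

Give $V$ an additional grading by \emph{weight}, the total exponent of $\chi_1$ and $\chi_2$. Since $m_1,m_2\geq2$, the module $Z$ has no non-zero elements of weight zero. So $(\chi_1,\chi_2)Z$ lies in weights at least two. The module $A(V)$ is zero if $d\geq2$, and has weight two if $d=1$. Thus $A(Z)$ also lies in weights at least two.

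Take $a=1\otimes\chi_3^l$, which is non-zero for all $l$ because $m_3=\infty$. Then $(\chi_2a,-\chi_1a)$ is non-zero and has weight one. It does not belong to $A(Z)+(\chi_1,\chi_2)Z$, so $\Phi(\bar a)$ has no representative in $A(H(G))$. Hence $G$ is obstructed, and so is $F$.

Finally, $H(G)$ is finitely generated over the polynomial ring on the $d$ variables with $m_i=\infty$. The element $(\chi_2,-\chi_1)\in Z$ generates a free module over this ring. So the complexity is $d$.
\end{proof}

This gives the first of our two main results.

\begin{thm}\label{thm:main}
Let $c\geq3$ and $1\leq d\leq c$. The module $M_d$ has complexity $d$, and no lifting of any tail of its minimal resolution has $t_1t_2=t_2t_1$ on that tail. In particular, Conjecture~\ref{conj} is false over $R$, and the module~(\ref{eq:M}) is a counterexample.
\end{thm}

\begin{proof}
Every tail of $F$ is minimal, and is obstructed by Proposition~\ref{prop:compute}. Apply Corollary~\ref{cor:obstruction}(1) and Lemma~\ref{lem:explicit}.
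\end{proof}

\begin{rem}
The case $d=1$ shows that the conjecture fails even for modules with bounded Betti numbers. For a small example with $d=c$, take $R=k[x,y,z]/(x^2,y^2,z^2)$. The module~(\ref{eq:M}) then has length nine, and its Betti numbers begin $3,4,5,7,10,14$. In characteristic two this ring is the group algebra of $(\mathbb Z/2)^3$.
\end{rem}

\section{Arbitrary commuting families}\label{sec:finite}

In this section we drop all assumptions on where the operators come from.

\begin{thm}\label{thm:finite}
Let $3\leq d\leq c$. Then $M_d$ is not strictly finite. In particular, the module~(\ref{eq:M}) is not strictly finite.
\end{thm}

The plan is to show that a commuting family would split off the torsion in cohomology by a map of complexes, as in Corollary~\ref{cor:obstruction}(2). For two commuting homogeneous operators $\zeta_1,\zeta_2$, we write $H^i_\zeta$ for graded local cohomology with respect to $(\zeta_1,\zeta_2)$. It is computed by the \v Cech complex.

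\subsection{Lifting the torsion submodule}

\begin{lem}\label{lem:lift}
Suppose that $R$ is complete. Let $C$ be a minimal free complex concentrated in degrees at least $n$. Let $\zeta_1,\zeta_2$ be commuting chain endomorphisms of $C$ of negative even degrees, and put $W=H(C)$. If $H^1_\zeta(W)$ vanishes in degrees at least $n$, then there is a map $C\to C'$ of free complexes for which $H(C')\to W$ is injective with image $H^0_\zeta(W)$.
\end{lem}

\begin{proof}
Put $L=\Hom_R(C,R)$. This is a graded $R[\zeta_1,\zeta_2]$-module, free over $R$, with $L\otimes_Rk=W$. For an $R$-module $B$ of finite length, put
\[
\Gamma(B)=H^0_\zeta(L\otimes_RB).
\]
The module $L\otimes_RB$ has a finite filtration whose quotients are copies of $W$. Hence $H^1_\zeta(L\otimes_RB)$ vanishes in degrees at least $n$. As $\Gamma(B)$ is concentrated in those degrees, the functor $\Gamma$ is exact.

For a finitely generated $R/\m^j$-module $B$, the natural map
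\[
\Gamma(R/\m^j)\otimes_RB\longrightarrow\Gamma(B)
\]
is an isomorphism. Indeed, it is one when $B$ is free, and both sides are right exact. Exactness of $\Gamma$ now shows that $\Gamma(R/\m^j)$ is flat over $R/\m^j$, and so it is free of finite rank in each degree. Moreover, its reduction modulo $\m^{j-1}$ is $\Gamma(R/\m^{j-1})$.

Let $L'\subset L$ be the degreewise inverse limit of the $\Gamma(R/\m^j)$. A homogeneous basis of $\Gamma(k)=H^0_\zeta(W)$ lifts to a basis of $L'$. This basis is linearly independent in $L/\m L$, so $L'$ is a degreewise direct summand of $L$. The differential of $L$ commutes with $\zeta_1$ and $\zeta_2$. It therefore preserves each $\Gamma(R/\m^j)$, and hence $L'$. It vanishes on $L'/\m L'\subset W$. The complex $C'=\Hom_R(L',R)$ has the required property.
\end{proof}

\subsection{Choosing two parameters}

We use three standard facts, for which see~\cite{BH}. The dimension of a finitely generated graded module is determined by its Hilbert series. Prime avoidance holds for homogeneous elements of positive degree. Part of a homogeneous system of parameters of a Cohen--Macaulay module is a regular sequence on it.

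\begin{lem}\label{lem:parameters}
Let $d\geq3$ and $n>n_0$, and put $W=H(F_{\geq n})$. Suppose that $\eta_1,\dots,\eta_r$ are commuting $S$-linear endomorphisms of $W$ of positive degrees, and that $W$ is finitely generated over $P=k[\eta_1,\dots,\eta_r]$. Then there are homogeneous $\zeta_1,\zeta_2\in P$ of positive degrees such that $H^0_\zeta(W)=A(W)$ and $H^1_\zeta(W)$ vanishes in degrees at least $n$.
\end{lem}

\begin{proof}
The ring $S$ acts on $V$ through $S_d=k[\chi_1,\dots,\chi_d]$, and $V$ is free over $S_d$. So $Z$ consists of the pairs $(\chi_2v,-\chi_1v)$ with $v\in V$, and it is free over $S_d$ as well. By Proposition~\ref{prop:compute},
\[
W=T\oplus Z^{\geq n},\qquad T=A(W),
\]
where $T$ is a truncation of $\overline V$. The dimensions of $W$ and $T$ are $d$ and $d-2$. Since the $\eta_i$ are $S$-linear, $T$ is a $P$-submodule.

No prime $\mathfrak p$ with $\dim P/\mathfrak p>d-2$ contains $\Ann_PT$. Choose a homogeneous $\zeta_1\in\Ann_PT$ of positive degree outside the minimal primes of $W$ of dimension $d$. Then choose such an element $\zeta_2$ outside the minimal primes of $W/\zeta_1W$ of dimension $d-1$. We obtain
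\begin{equation}\label{eq:dim}
\dim W/(\zeta_1,\zeta_2)W\leq d-2.
\end{equation}

The $\zeta_i$ induce $S_d$-linear endomorphisms of $W/T=Z^{\geq n}$. The quotient $Z/Z^{\geq n}$ has finite length and $Z$ has depth $d\geq2$, so
\[
\Ext^i_{S_d}(Z/Z^{\geq n},Z)=0\qquad\text{for }i=0,1.
\]
Hence these endomorphisms extend uniquely to $Z$. The extensions commute, by uniqueness. The module $Z$ is Cohen--Macaulay of dimension $d$ over $S_d[\zeta_1,\zeta_2]$, since $\chi_1,\dots,\chi_d$ is a regular system of parameters on it. By~(\ref{eq:dim}), the quotient $Z/(\zeta_1,\zeta_2)Z$ has dimension at most $d-2$. Thus $\zeta_1,\zeta_2$ is a regular sequence on $Z$, and $H^0_\zeta(Z)=H^1_\zeta(Z)=0$.

It follows that
\[
H^0_\zeta(W/T)=0,\qquad H^1_\zeta(W/T)\cong Z/Z^{\geq n}.
\]
Both $\zeta_i$ kill $T$, so $H^0_\zeta(T)=T$ and $H^1_\zeta(T)=0$. The long exact sequence for $T\subset W$ gives $H^0_\zeta(W)=T$. It also embeds $H^1_\zeta(W)$ in $Z/Z^{\geq n}$, which is concentrated in degrees less than $n$.
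\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Suppose that $\eta_1,\dots,\eta_r$ act on $F_{\geq n}$ as in the definition of strict finiteness. We may assume that $n>n_0$. We may also assume that $Q$ is complete, because completion preserves liftings, the module $H(F)$ and the operation $\Phi$.

By Proposition~\ref{prop:natural}, the $\eta_i$ act $S$-linearly on $W=H(F_{\geq n})$. Take $\zeta_1,\zeta_2$ from Lemma~\ref{lem:parameters}, and lift them to homogeneous polynomials in the $\eta_i$ with coefficients in $R$. These are commuting chain endomorphisms of $F_{\geq n}$. Lemma~\ref{lem:lift} gives a map $F_{\geq n}\to C'$ for which $H(C')\to W$ is injective with image $A(W)$. By Corollary~\ref{cor:obstruction}(2), the complex $F_{\geq n}$ is not obstructed. This contradicts Proposition~\ref{prop:compute}.
\end{proof}

\section{Codimension two and complexity two}\label{sec:two}

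It remains to see that the bounds in Theorems~\ref{thm:main} and~\ref{thm:finite} are sharp. The codimension two case is known~\cite{AB00,EP16}. We give a direct argument which also treats modules of complexity two, and which works for any residue field. The idea is to remove the mixed operator one degree at a time.

\begin{prop}\label{prop:two}
Let $C$ be a minimal free complex. Let $\tau_1,\tau_2$ be chain endomorphisms of degree $-2l<0$ which commute up to homotopy. Suppose that, in all large degrees, no non-zero class in $H(C)$ is killed by both of them. Then $\tau_1$ and $\tau_2$ are homotopic to chain maps which commute on a tail of $C$.
\end{prop}

\begin{proof}
Write $[\tau_1,\tau_2]=[\partial,u]$. For maps $s_1,s_2$ of degree $1-2l$, put $\tau_i'=\tau_i+[\partial,s_i]$. Then
\[
[\tau_1',\tau_2']=[\partial,u'],\qquad\text{where }u'=u+[s_1,\tau_2]+[\tau_1',s_2].
\]
It suffices to arrange that $u'=0$ on $C_j$ for all $j\geq j_0$. We set $s_1=s_2=0$ on $C_j$ for $j<j_0$, and continue by induction on $j$.

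Suppose that the $s_i$ have been defined in degrees less than $j$. Write $\sigma_i$ for the unknown restriction of $s_i$ to $C_j$. On $C_j$, the equation $u'=0$ reads
\[
(\tau_2+s_2\partial)\sigma_1-\tau_1'\sigma_2
=u+s_1\tau_2-s_2(\tau_1+s_1\partial).
\]
Apart from $\sigma_1$ and $\sigma_2$, every map here has already been defined on the module to which it is applied. Since $C_j$ is free, there is a solution provided that
\[
(\tau_2+s_2\partial,\ -\tau_1')\colon C_{j-2l+1}\oplus C_{j-2l+1}\longrightarrow C_{j-4l+1}
\]
is surjective. Modulo $\m$ this map is $(\tau_2,-\tau_1)$. Its $k$-linear dual is injective for all large $j$, by hypothesis. Nakayama's lemma therefore gives surjectivity for all $j\geq j_0$, once $j_0$ is large enough.
\end{proof}

\begin{thm}\label{thm:positive}
If $c=2$, then every $R$-module has commuting operators. For any $c$, every $R$-module of complexity at most two is strictly finite.
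\end{thm}

\begin{proof}
Let $C$ be the minimal resolution of the module, and put $E=H(C)$.

If $c=2$, then $A(E)$ has finite length by Theorem~\ref{thm:gulliksen}. So Proposition~\ref{prop:two} applies to $t_1$ and $t_2$. The resulting maps $t_i+[\partial,s_i]$ are again CI operators. Indeed, if $\tilde s_i$ lifts $s_i$, then
\[
\Big(D+\sum_if_i\tilde s_i\Big)^2=\sum_if_i\Big(t_i+[D,\tilde s_i]+\tilde s_i\sum_jf_j\tilde s_j\Big).
\]

If the complexity is at most two, choose homogeneous $g_1,g_2\in S$ of the same positive degree such that $E$ is finitely generated over $k[g_1,g_2]$. The submodule killed by both has finite length. Represent $g_1$ and $g_2$ by polynomials $\tau_1$ and $\tau_2$ in the CI operators, and apply Proposition~\ref{prop:two}.
\end{proof}

When $c\leq1$ there is nothing to commute. Combining the three theorems, we can say exactly over which rings the conjecture holds.

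\begin{cor}
For any $c\geq0$, the following are equivalent.
\begin{enumerate}
\item Every $R$-module has commuting operators.
\item Every $R$-module is strictly finite.
\item The codimension $c$ is at most two.\qed
\end{enumerate}
\end{cor}

\section{Directions for further work}

We have determined the rings over which Conjecture~\ref{conj} holds, but not the individual modules which satisfy it. The operation $\Phi$ only records the mixed operator modulo $\m$, and only on classes killed by two of the variables. A complete obstruction theory would have to use the whole Koszul dual of the polynomial ring, together with the powers of $\m$. It would also be interesting to know which finite groups have modules that fail to be strictly finite. The results above answer this for abelian $p$-groups in characteristic $p$, whose group algebras are complete intersections: such modules exist exactly when the rank is at least three.

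\end{document}
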